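\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CP}{\mathbb{CP}}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\Euc}{Euc}
\DeclareMathOperator{\Flux}{Flux}
\DeclareMathOperator{\id}{id}

\title{Closed characteristics on stable hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
In every odd dimension at least seven, we construct a closed simply connected manifold carrying a stable Hamiltonian structure with no closed Reeb orbit. Thus Weinstein's conjecture, with its original hypothesis $H^1=0$, does not extend from hypersurfaces of contact type to stable ones, although it does in dimension three. We also construct symplectomorphisms without periodic points on closed simply connected manifolds, in every even dimension where the Euler characteristic allows it.
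\end{abstract}
\maketitle

\section{Introduction}
Finding a periodic orbit on a prescribed energy level is one of the oldest questions of Hamiltonian dynamics. Weinstein \cite{Weinstein} conjectured that a closed hypersurface $\Sigma$ of contact type with $H^1(\Sigma;\R)=0$ carries a closed characteristic. Viterbo \cite{Viterbo} proved this in $\R^{2n}$, and Taubes \cite{Taubes} proved it in dimension three. Neither proof needs the assumption on $H^1$.

Hofer and Zehnder \cite{HZ} singled out the larger class of stable hypersurfaces, to which many of the existence proofs apply. A \emph{stable Hamiltonian structure} on a closed manifold $\Sigma^{2n-1}$ is a pair $(\omega,\lambda)$, consisting of a closed two-form and a one-form, such that
$$
\lambda\wedge\omega^{n-1}\neq0\quad\text{everywhere},\qquad \ker\omega\subset\ker d\lambda
$$
(see \cite{CV}). Its \emph{Reeb field} $R$ is defined by $\iota_R\omega=0$ and $\lambda(R)=1$. We call the structure \emph{aperiodic} if $R$ has no closed orbit. A hypersurface in a symplectic manifold is \emph{stable} if the restriction of the symplectic form is part of such a pair.

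In this class, some hypothesis like Weinstein's is needed. Zehnder \cite{Zehnder} found aperiodic stable tori, and Herman \cite{Herman} showed that their aperiodicity can survive smooth perturbations. Usher \cite{Usher} placed such hypersurfaces in many closed symplectic manifolds, including the $K3$ surface. There the ambient manifold can be simply connected, but the hypersurface has $H^1\neq0$. On the other hand, Hutchings and Taubes \cite{HT} proved that a closed connected three-manifold with an aperiodic stable Hamiltonian structure is a torus bundle over the circle. In dimension three, therefore, Weinstein's statement remains true when ``contact type'' is replaced by ``stable''. To our knowledge, this stable form of the conjecture has been undecided in all higher dimensions. We show that it fails from dimension seven on, even for simply connected hypersurfaces.

\begin{theorem}\label{thm:main}
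For every $n\geq4$ there are a closed simply connected symplectic manifold $M^{2n}$ and a smooth function $H:M\to[0,2]$ such that:
\begin{enumerate}
\item the Hamiltonian flow of $H$ has no nonconstant periodic orbit;
\item every $c\in(0,1)$ is a regular value, and $H^{-1}(c)$ is a connected, simply connected, stable hypersurface.
\end{enumerate}
In particular, in every odd dimension at least seven there is a closed simply connected manifold with an aperiodic stable Hamiltonian structure.
\end{theorem}

The construction resembles the method of Allout and Chaib \cite{AC}, which builds on \cite{ABZ}, for producing compact semi-Riemannian manifolds without closed geodesics. They list the possible holonomies of closed orbits in a product of Lie groups, and then choose an irreducible lattice that avoids all their conjugates. We apply this in Theorem~\ref{thm:sol}, and a similar criterion holds for any product of a contact Lie group with a symplectic vector space. When the group is $\Euc$, the group of direct isometries of the plane, the Reeb field makes a full turn inside a plane containing no lattice vector. This turning allows symmetries that reverse every closed one-form, and a Kummer construction then kills the fundamental group.

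One dimension remains between Theorem~\ref{thm:main} and \cite{HT}, and we do not settle it.
\begin{problem}\label{prob:five}
Does every stable Hamiltonian structure on a closed five-manifold with $H^1(\Sigma;\R)=0$ have a closed Reeb orbit?
\end{problem}
A positive answer would contain Weinstein's original conjecture in dimension five.

\subsection{Existence of closed characteristics in natural classes}
\subsubsection{Finite capacity}
A stable hypersurface with a neighborhood of finite Hofer--Zehnder capacity carries a closed characteristic \cite{HZ}. This covers all closed stable hypersurfaces of $\R^{2n}$. Consequently, the aperiodic spheres of Ginzburg \cite{Ginzburg} are not stable.

\subsubsection{Displaceable hypersurfaces}
Schlenk \cite{Schlenk} obtained closed characteristics on displaceable stable hypersurfaces of tame symplectic manifolds.

\subsubsection{Convex Hamiltonians}
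Macarini and Paternain \cite{MP} proved that every stable energy level of a Tonelli Hamiltonian on a closed manifold contains a closed orbit.

All of these results use information on the ambient manifold. Theorem~\ref{thm:main} shows that such information cannot be replaced by simple connectivity of the hypersurface.

\subsection{Remarkable examples}
\subsubsection{Dimension five, without a cross-section}
Zehnder's flows are suspensions. A lattice of the kind used in \cite{AC} gives an example that is not even finitely covered by a suspension.
\begin{theorem}\label{thm:sol}
There is an aperiodic stable Hamiltonian structure on a closed five-manifold such that the Reeb flow has no global cross-section in any finite cover.
\end{theorem}

\subsubsection{A real-analytic example}
The structure in Theorem~\ref{thm:main} is only smooth. Under Weinstein's hypothesis alone, one can do better.
\begin{theorem}\label{thm:flat}
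There is a closed flat seven-manifold $\Sigma$ with $H^1(\Sigma;\R)=0$ carrying a real-analytic, locally homogeneous, aperiodic stable Hamiltonian structure.
\end{theorem}

\subsubsection{Discrete time}
For maps, the corresponding question can be answered in all dimensions.
\begin{theorem}\label{thm:map}
Let $n\geq1$. There is a closed simply connected symplectic $2n$-manifold admitting a symplectomorphism without periodic points if and only if $n\geq3$.
\end{theorem}

\subsection{Further discussion}
In the example of Theorem~\ref{thm:main}, the form $\omega$ has incommensurable periods on $\Sigma$ (Remark~\ref{rem:periods}). So the example says nothing about the Weinstein conjecture for contact forms. We do not know whether this irrationality is unavoidable.
\begin{problem}
Is there an aperiodic stable Hamiltonian structure $(\omega,\lambda)$ on a closed manifold with $[\omega]$ rational? Is there one with $\omega$ exact?
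\end{problem}

\section{General construction}
\subsection{Twisted products}
Hamiltonian vector fields are defined by $\iota_{X_H}\Omega=-dH$.

Let $G$ be a connected Lie group with a left-invariant contact form $\alpha$. Its Reeb field is a left-invariant field $r$. Let $(P,\sigma)$ be a symplectic manifold, and let $\Gamma$ be a subgroup of $G\times\operatorname{Symp}(P,\sigma)$. An element $\gamma=(\gamma_1,\gamma_2)$ acts on $G\times P$ by $(g,w)\mapsto(\gamma_1g,\gamma_2w)$. Assume that this action is free, properly discontinuous and cocompact, and put
$$
\Sigma=\Gamma\backslash(G\times P),\qquad \omega=d\alpha+\sigma,\qquad \lambda=\alpha .
$$
The kernel of $\omega$ is spanned by $(r,0)$, which lies in the kernel of $d\alpha$. Hence $(\omega,\lambda)$ is a stable Hamiltonian structure on $\Sigma$. Its Reeb flow is induced by
\begin{equation}\label{eq:flow}
(g,w)\longmapsto(g\exp(tr),w).
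\end{equation}

\subsection{Closed orbits on compact quotients}
Following the terminology of \cite{AC}, we call
$$
\mathcal H(\alpha)=\{\exp(tr)\mid t>0\}
$$
the \emph{holonomy locus}. The next lemma is the counterpart of their closing criterion.

\begin{lemma}\label{lem:holonomy}
The Reeb flow on $\Sigma$ has a closed orbit if and only if there is $(\gamma_1,\gamma_2)\in\Gamma$ such that $\gamma_1$ is conjugate to an element of $\mathcal H(\alpha)$ and $\gamma_2$ has a fixed point.
\end{lemma}
\begin{proof}
By \eqref{eq:flow}, the orbit of $[g,w]$ closes at time $t>0$ exactly when some $\gamma\in\Gamma$ satisfies $\gamma_1g=g\exp(tr)$ and $\gamma_2w=w$.
\end{proof}

\begin{example}\label{ex:zehnder}
Take $G=\R$, $\alpha=dx$, and $P=\R^2$ with its area form $\sigma$. Let $L\subset\R\times\R^2$ be the lattice generated by
$$
(0,1,0),\qquad(0,0,1),\qquad(1,\sqrt2,0).
$$
Since $\sqrt2$ is irrational, $L\cap(\R\times\{0\})=\{0\}$. A nonzero translation has no fixed point, so the flow of $\partial_x$ on
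$$
T:=(\R\times\R^2)/L
$$
has no closed orbit. This is one of Zehnder's tori \cite{Zehnder}. We keep the notation $L$, $T$, $\sigma$, and write $u=(x,w)$ for the points of $T$.
\end{example}

\begin{example}\label{ex:euc}
Identify $\Euc$ with $\R^2\times S^1$, where $S^1=\{p_1^2+p_2^2=1\}$, and take
$$
\alpha=p_1\,dx_1+p_2\,dx_2,\qquad r=p_1\partial_{x_1}+p_2\partial_{x_2}.
$$
The conjugates of the elements of $\mathcal H(\alpha)$ are exactly the nonzero translations of the plane. Let a lattice $\Lambda\subset\R^2\times\R^{2m}$ act by translations on $\Euc\times\R^{2m}$. By Lemma~\ref{lem:holonomy}, the quotient is aperiodic if and only if $\Lambda\cap(\R^2\times\{0\})=\{0\}$.
\end{example}

\begin{remark}
Twisted products are foliated by contact manifolds. Foliated Reeb flows without closed orbits were studied by del Pino and Presas \cite{dPP}.
\end{remark}

\section{Examples of independent interest}
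\subsection{A quotient of $\Sol\times\R^2$}
Write $\Sol=\R^2\rtimes\R$, with product
$$
(x,y,z)(x',y',z')=(x+e^zx',\,y+e^{-z}y',\,z+z').
$$
The form $\alpha=e^{-z}dx+e^zdy$ is a left-invariant contact form, with Reeb field $r=\frac12(e^z\partial_x+e^{-z}\partial_y)$. All conjugates of $\mathcal H(\alpha)$ lie in the normal subgroup $V=\{z=0\}$ and are different from the identity.

\begin{proof}[Proof of Theorem~\ref{thm:sol}]
Let $A\in\operatorname{SL}(4,\Z)$ be the companion matrix of $t^4-t^3-t^2-t+1$. Its eigenvalues satisfy $t+t^{-1}=(1\pm\sqrt{13})/2$. So two of them are real, say $\mu>1$ and $\mu^{-1}$, and the other two are nonreal of modulus one. The polynomial has no rational root, and its real quadratic factors are not rational. It is therefore irreducible, and no eigenvalue is a root of unity.

Choose a splitting $\R^4=V\oplus P$ in which $A$ acts as $\operatorname{diag}(\mu,\mu^{-1})$ on $V$ and as a rotation on the plane $P$. Let $\Lambda$ be the lattice $\Z^4$. The span of $\Lambda\cap V$ is a proper rational $A$-invariant subspace, so $\Lambda\cap V=\{0\}$.

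Let $\Gamma=\Lambda\rtimes_A\Z$ act on $\Sol\times P=\R^4\times\R$, with $\Lambda$ acting by translations and the generator of $\Z$ by $(v,z)\mapsto(Av,z+\log\mu)$. This action is of the type considered in Section~2, and the quotient $\Sigma$ is the mapping torus of $A$ on $\R^4/\Lambda$. If $\gamma_1\in V$, then $\gamma\in\Lambda$, so $\gamma_2$ is a translation. If moreover $\gamma_2$ has a fixed point, then $\gamma\in\Lambda\cap V=\{0\}$. By Lemma~\ref{lem:holonomy}, the structure is aperiodic.

A connected finite cover $\Sigma'$ is a torus bundle with monodromy $A^k$ for some $k\geq1$. As $A^k-\id$ is invertible, $H^1(\Sigma';\R)$ is spanned by $[dz]$. A global cross-section would give a closed one-form $\theta=a\,dz+d\phi$ with $\theta(R)>0$. But $dz(R)=0$, so $\theta(R)$ vanishes at a maximum of $\phi$.
\end{proof}

\subsection{A flat manifold with $H^1=0$}
\begin{proof}[Proof of Theorem~\ref{thm:flat}]
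In Example~\ref{ex:euc}, take $m=2$ and $\Lambda=L\times L$. Here the $i$-th copy of $L$ acts on the coordinates $u_i=(x_i,w_i)$. Then $\Lambda$ meets the plane $\{w_1=w_2=0\}$ trivially. We obtain an aperiodic, real-analytic, locally homogeneous structure on $T\times T\times S^1$, namely
$$
\omega=\sum_{i=1}^2(dp_i\wedge dx_i+\sigma_i),\qquad \lambda=\sum_{i=1}^2p_i\,dx_i .
$$
Fix $e\in T$ of order two, and put
\begin{align*}
s_1(u_1,u_2,p_1,p_2)&=(-u_1,\,u_2+e,\,-p_1,\,p_2),\\
s_2(u_1,u_2,p_1,p_2)&=(u_1+e,\,-u_2,\,p_1,\,-p_2).
\end{align*}
These are commuting involutions that preserve $\omega$, $\lambda$ and the flat metric. Neither has a fixed point, since $e\neq0$. Their product has none either, since it acts on $S^1$ by $p\mapsto-p$.

Let $\Sigma$ be the quotient by the group that they generate. A closed orbit in $\Sigma$ would lift to a closed orbit, so $\Sigma$ is aperiodic. Finally, $H^1(T\times T\times S^1;\R)$ is the sum of the first cohomology groups of the three factors, and each summand is preserved. The map $s_1$ acts by $-1$ on the first and third summands, and $s_2$ acts by $-1$ on the second. Hence $H^1(\Sigma;\R)=0$.
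\end{proof}

\subsection{A symplectomorphism without periodic points}
We glue two pieces, each of which fibers equivariantly over a torus translation of infinite order. For this we need such a translation to extend over a simply connected filling.

We use two standard facts \cite{MS}. First, a symplectic surface with trivial normal bundle in a symplectic four-manifold has a neighborhood symplectomorphic to its product with a disc. Second, let $E$ be a torus of area $a_E$, and let $\psi$ be an area-preserving diffeomorphism acting trivially on $H_1(E)$. Define
$$
\Flux(\psi)\in\operatorname{Hom}(H_1(E),\R/a_E\Z)
$$
by assigning to a loop $\ell$ the area of a chain with boundary $\psi(\ell)-\ell$. Then $\Flux$ is a homomorphism, it is bijective on translations, and its kernel is the Hamiltonian group.

\begin{proposition}\label{prop:push}
There are a closed symplectic four-manifold $S$, a symplectic torus $E\subset S$ with a product neighborhood $E\times D$, and a symplectomorphism $\psi$ of $S$ such that:
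\begin{enumerate}
\item $S\setminus E$ is simply connected;
\item $\psi=\tau\times\id$ on $E\times D$, where $\tau$ is a translation of infinite order.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{The pair $(S,E)$.} Let $C\subset\CP^2$ be a smooth cubic, and normalize the area of a line to be $1$. Choose coordinates $(a,b)\in\R/\Z\times\R/3\Z$ on $C$ in which the area form is $da\wedge db$. Nine disjoint circles $\{b=b_j\}$ have disjoint product neighborhoods $U_j\subset\CP^2$, with coordinates $(a,b,z)$ and $C\cap U_j=\{z=0\}$. On $U_j$ consider the compactly supported Hamiltonian
$$
k_j=h(b-b_j)\,\chi(|z|^2),
$$
where $h(s)=s$ near $0$ and $\chi=1$ near $0$. Near the circle $\{b=b_j,\ z=0\}$ its flow rotates $a$ at unit speed. So its time-one map is the identity there.

In that region, choose a small round ball centered at $(0,b_j,0)$, meeting $C$ in a disc of area $\delta_j$. Take $1,\delta_1,\dots,\delta_9$ linearly independent over $\Q$. Let $S$ be the symplectic blow-up along these nine balls, and let $E$ be the proper transform of $C$. Thus $E$ is obtained from $C$ by collapsing the nine discs. It has self-intersection $9-9=0$ and area $a_E=3-\sum\delta_j$.

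By Zariski's theorem \cite{Zariski}, $\pi_1(\CP^2\setminus C)$ is generated by a meridian. Hence so is $\pi_1(S\setminus E)$. This meridian bounds a disc in any exceptional sphere, since such a sphere meets $E$ once, transversally. This proves (1).

\emph{The flux.} Let $\mathcal G$ be the group of symplectomorphisms of $S$ that preserve $E$ and act trivially on $H_1(E)$. The time-one map of $k_j$ is the identity near all nine balls, so it induces an element $\psi_j\in\mathcal G$. On $C$ it is given by $(a,b)\mapsto(a\pm h'(b-b_j),b)$.

Let $\ell\subset C$ be the loop $\{a=\frac12\}$, which avoids the discs. The chain swept out by $\ell$ under the flow of $k_j$ has area $\pm\int h'=0$. It covers the $j$-th disc exactly once and misses the others. Its image in $E$ therefore has area $\pm\delta_j$, that is,
$$
\Flux(\psi_j|_E)(\ell)=\pm\delta_j \pmod{a_E}.
$$

\emph{The framing.} Fix a product neighborhood $E\times D$. The normal derivative of an element of $\mathcal G$ is a map $E\to\operatorname{Sp}(2,\R)$. Its homotopy class defines a homomorphism $\kappa:\mathcal G\to H^1(E;\Z)\cong\Z^2$. So there is $(n_1,n_2,n_3)\neq0$ such that
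$$
\psi=\psi_1^{n_1}\psi_2^{n_2}\psi_3^{n_3}
$$
satisfies $\kappa(\psi)=0$. As $\delta_1,\delta_2,\delta_3,a_E$ are independent over $\Q$, the flux of $\psi|_E$ has infinite order. Let $\tau$ be the translation with the same flux. Hamiltonian isotopies of $E$ extend to $S$ by cutting off in $D$, and this does not change $\kappa$. So we may assume that $\psi|_E=\tau$.

\emph{The normal form.} The germ $\psi'=\psi\circ(\tau^{-1}\times\id)$ along $E$ is symplectic, fixes $E$ pointwise, and has null-homotopic normal derivative. By uniqueness of tubular neighborhoods, it is joined to the identity by germs that fix $E$ pointwise and whose derivatives along $E$ are symplectic. Moser's argument, applied with parameters, makes these germs symplectic without changing the endpoints. The generating vector field vanishes along $E$, so it is Hamiltonian near $E$. Cutting off its Hamiltonian gives a symplectomorphism $\Phi$ of $S$ equal to $\psi'$ near $E$. Replacing $\psi$ by $\Phi^{-1}\psi$ and shrinking $D$, we obtain (2).
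\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:map}]
A closed simply connected manifold of dimension two or four has positive Euler characteristic. By Fuller's theorem \cite{Fuller}, every homeomorphism of a compact manifold with nonzero Euler characteristic has a periodic point. So $n\geq3$ is necessary.

Conversely, let $\rho$ be the radius of $D$. The map $j(se^{i\theta})=\sqrt{\rho^2-s^2}\,e^{-i\theta}$ is an area-preserving involution of the open punctured disc. Glue
$$
X_1=(S\setminus E)\times E\qquad\text{and}\qquad X_2=E\times(S\setminus E)
$$
by $((v_1,z),v_2)\sim(v_1,(v_2,j(z)))$. The result is the symplectic sum \cite{Gompf} of $S\times E$ and $E\times S$ along $E\times E$. It is a closed symplectic six-manifold $X$.

Each $\pi_1(X_i)$ is generated by loops in its factor $E$. These can be placed in the connected overlap, and they are contractible in the other piece because $S\setminus E$ is simply connected. By van Kampen's theorem, $X$ is simply connected.

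The maps $\psi\times\tau$ on $X_1$ and $\tau\times\psi$ on $X_2$ agree on the overlap, so they define a symplectomorphism $\varphi$ of $X$. Each $X_i$ is invariant and projects equivariantly onto $(E,\tau)$. Hence $\varphi$ has no periodic point. For $n>3$, take $\varphi\times\id$ on $X\times\CP^{n-3}$.
\end{proof}

\begin{remark}
The manifold $X$ is modeled on Schoen's fiber product of two rational elliptic surfaces \cite{Schoen}. The maps $\psi_j$ are close in spirit to the Lagrangian translations of Hacking and Keating \cite{HK}.
\end{remark}

\section{A simply connected stable hypersurface without closed characteristics}
We return to the aperiodic torus $T\times T\times S^1$ from the proof of Theorem~\ref{thm:flat}, and now take $e=0$. The involutions then have fixed points, which kill the fundamental group of the quotient. To resolve the singularities without disturbing the flow, we replace the circle $p_1^2+p_2^2=1$ by a curve that is straight near the coordinate axes.

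\subsection{The Kummer surface}
Endow the four-torus $T\times\R/2\Z$, with coordinates $(x,w,p)$, with the symplectic form
$$
\Omega_0=dp\wedge dx+\sigma .
$$
We represent $p$ in $[-1,1]$. The involution $(u,p)\mapsto(-u,-p)$ is symplectic. It has eight fixed points in $\{p=0\}$ and eight in $\{|p|=1\}$. Around them choose disjoint round balls, contained in $\{|p|<\frac18\}\cup\{|p|>\frac78\}$.

In the quotient, remove the interior of each ball and collapse the Hopf circles of its boundary $S^3/\pm1$. This is a symplectic cut \cite{Lerman}. It produces a closed symplectic manifold $(K,\Omega)$, the Kummer surface, in which each ball has been replaced by a sphere of self-intersection $-2$. Away from these spheres, $\Omega$ is induced by $\Omega_0$. The region $\{\frac18<|p|<\frac78\}$ of $K$ is identified with $T\times(\frac18,\frac78)$ by choosing the representative with $p>0$.

\begin{lemma}\label{lem:pi1}
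For $\frac18<a<\frac78$, the open sets $\{|p|<a\}$ and $\{|p|>a\}$ of $K$, each taken with its eight spheres, are simply connected. So is $K$.
\end{lemma}
\begin{proof}
Let $U=\{|p|<a\}$, and let $U'$ be the complement of the spheres in $U$. The universal cover of $U'$ is $\R^3\times(-a,a)$ minus closed balls centered at the points of $\frac12L\times\{0\}$. The deck group consists of the maps $(u,p)\mapsto\pm(u,p)+(l,0)$ with $l\in L$. It is generated by the point reflections $(u,p)\mapsto(l-u,-p)$.

Such a reflection preserves the ball centered at $(l/2,0)$. It is therefore represented, up to conjugacy, by a loop in a tubular neighborhood of one of the spheres, and this loop is contractible in $U$. The spheres have codimension two, so $\pi_1(U')\to\pi_1(U)$ is onto. Hence $U$ is simply connected.

The same argument applies to $\{|p|>a\}$. The last assertion follows from van Kampen's theorem.
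\end{proof}

\subsection{A Hamiltonian on $K$}
Choose an even smooth function $f:\R/2\Z\to[0,1]$ such that
$$
f=0\ \text{ for }|p|\leq\tfrac14,\qquad f'>0\ \text{ on }(\tfrac14,\tfrac34),\qquad f=1\ \text{ for }|p|\geq\tfrac34 .
$$
It is constant near each ball, so it induces a smooth function $F:K\to[0,1]$. The field $X_F$ vanishes outside $\{0<F<1\}=T\times(\frac14,\frac34)$. On this set,
\begin{equation}\label{eq:XF}
X_F=f'(p)\,\partial_x\neq0 .
\end{equation}
By Example~\ref{ex:zehnder}, $X_F$ has no nonconstant periodic orbit.

Choose also an odd smooth function $g:\R\to\R$ with $g=0$ for $|p|\leq\frac18$ and $g(p)=p$ for $|p|\geq\frac14$. On $\{|p|<\frac34\}$, the form $g(p)\,dx$ is invariant under the involution and vanishes near the balls. It induces a smooth one-form $\beta$ on $\{F<1\}\subset K$.

\begin{lemma}\label{lem:beta}
On $\{F<1\}$ we have $\iota_{X_F}d\beta=-dF$ and $\beta(X_F)\geq0$. The inequality is strict where $F>0$.
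\end{lemma}
\begin{proof}
Where $F=0$, both $X_F$ and $dF$ vanish. Where $0<F<1$, we have $\beta=p\,dx$. By \eqref{eq:XF},
$$
\iota_{X_F}d\beta=-f'(p)\,dp=-dF,\qquad \beta(X_F)=pf'(p)>0 .\qedhere
$$
\end{proof}

\begin{remark}
The aperiodic function $F$ on a $K3$ surface is of the type constructed by Usher \cite{Usher}. Its regular levels are three-tori. The point of what follows is that the sum of two copies has simply connected levels and keeps them stable. Stability of sums of Hamiltonians was used for a different purpose in \cite[Section~2]{MP}.
\end{remark}

\subsection*{The main example}
Endow $M=K\times K$ with the product symplectic form, and put
$$
H(q_1,q_2)=F(q_1)+F(q_2),\qquad \Sigma_c=H^{-1}(c)\quad(0<c<1).
$$
The flow of $H$ is the product of two copies of the flow of $F$. A nonconstant periodic orbit would have a nonconstant periodic component, so there is none.

On $\Sigma_c$, both numbers $F(q_i)$ are smaller than $1$, and at least one of them is positive. Thus $dH\neq0$ along $\Sigma_c$, and $\Sigma_c$ is a closed hypersurface of dimension seven. Its characteristics are the orbits of $X_H$.

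\subsection{Properties of $\Sigma_c$}
\begin{lemma}\label{lem:stable}
The hypersurface $\Sigma_c$ is stable.
\end{lemma}
\begin{proof}
Let $\lambda=\beta_1+\beta_2$ be the sum of the pull-backs of $\beta$ from the two factors. It is defined on $\{F<1\}\times\{F<1\}$, which contains $\Sigma_c$. By Lemma~\ref{lem:beta},
$$
\iota_{X_H}d\lambda=-dH,
$$
and this form vanishes on $T\Sigma_c$. Moreover, $\lambda(X_H)>0$ on $\Sigma_c$, because both summands are nonnegative and at least one is positive. Since $X_H$ spans the kernel of the restricted symplectic form, these are the two required conditions.
\end{proof}

\begin{lemma}\label{lem:simply}
The hypersurface $\Sigma_c$ is connected and simply connected.
\end{lemma}
\begin{proof}
Let $p_c\in(\frac14,\frac34)$ be defined by $f(p_c)=c$. The set $K_c=\{F<c\}=\{|p|<p_c\}$ is simply connected by Lemma~\ref{lem:pi1}. The open sets
$$
W_i=\{(q_1,q_2)\in\Sigma_c\mid F(q_i)<c\},\qquad i=1,2,
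$$
cover $\Sigma_c$.

On $W_1$ we have $F(q_2)=c-F(q_1)\in(0,1)$. Hence $q_2=(u_2,p_2)\in T\times(\frac14,\frac34)$, where $u_2$ is arbitrary and $p_2$ is a smooth function of $q_1$. The same holds on $W_2$ with the indices exchanged. This gives diffeomorphisms
$$
W_1\cong K_c\times T,\qquad W_2\cong T\times K_c,\qquad W_1\cap W_2\cong T\times T\times(\tfrac14,p_c).
$$
All three sets are connected. The map from $\pi_1(W_1\cap W_2)=L\times L$ to $\pi_1(W_1)=L$ is the second projection, and the map to $\pi_1(W_2)=L$ is the first projection. Each of the two groups is thus generated by loops that are contractible in the other set. By van Kampen's theorem, $\pi_1(\Sigma_c)$ is trivial.
\end{proof}

\begin{remark}\label{rem:periods}
A fiber $\{q_1\}\times T$ of $W_1$ contains two-tori of symplectic areas $1$ and $\sqrt2$. So no nonzero multiple of $[\omega]\in H^2(\Sigma_c;\R)$ is rational. Although $H^1(\Sigma_c;\R)=0$, the irrationality of the lattice survives in degree two.
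\end{remark}

\subsection{All dimensions}
Theorem~\ref{thm:main} is contained in the following statement.
\begin{corollary}
Let $n\geq4$, and pull $H$ back to $K\times K\times\CP^{n-4}$ with a product symplectic form. This manifold is closed and simply connected, and $H$ has no nonconstant periodic orbit on it. For every $c\in(0,1)$, the level $\Sigma_c\times\CP^{n-4}$ is a regular, connected, simply connected, stable hypersurface.
\end{corollary}
\begin{proof}
The ambient manifold and the levels are simply connected by Lemmas~\ref{lem:pi1} and~\ref{lem:simply}. The flow is trivial on the last factor, so it has no nonconstant periodic orbit. For the same reason, the pull-back of the form $\lambda$ of Lemma~\ref{lem:stable} stabilizes each level.
\end{proof}

\end{document}
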